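\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{question}{Question}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\LS}{LS}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cat}{{}^\frown}

\title[Categoricity in two successive cardinals]{Blurred coloring classes and categoricity in two successive cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a negative answer to Grossberg's question on categoricity in two successive cardinals. For every infinite cardinal $\lambda$ we construct, in ZFC, an abstract elementary class with L\"owenheim--Skolem number $\lambda$ that has the amalgamation property, is categorical in $\lambda$ and in $\lambda^+$, and has no model of size $\lambda^{++}$. We also prove that such a class can be stable in $\lambda$ if and only if $\lambda^{\aleph_0}=\lambda$. The models are colorings in which each color class is specified only up to a finite set.
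\end{abstract}

\maketitle

\section*{Introduction}

A basic problem about abstract elementary classes is to decide when good behavior in small cardinals has consequences in larger ones. Amalgamation by itself has few such consequences: the coloring classes of~\cite{BKS,KLH} can have disjoint amalgamation through a long initial segment of the cardinals and still have models of bounded size. Much more is expected of categoricity. The simplest test is the following question of Grossberg, recorded as Problem~(5) in~\cite{Sh576}; see~\cite{Be,MY} for recent discussions.

\begin{question}
Let $K$ be an abstract elementary class and let $\lambda\ge\LS(K)$. If $K$ is categorical in $\lambda$ and in $\lambda^+$, must $K$ have a model of size $\lambda^{++}$?
\end{question}

The question descends from Shelah's theorem that no sentence of $L_{\omega_1,\omega}(Q)$ has exactly one uncountable model~\cite{Sh48}. In~\cite{Sh88}, Shelah obtained a positive answer for $\lambda=\aleph_0$ when the class is $PC_{\aleph_0}$, using the undefinability of well-order. For arbitrary classes he proved, from a weak form of GCH, that categoricity in the \emph{three} cardinals $\lambda$, $\lambda^+$, $\lambda^{++}$ gives a model of size $\lambda^{+++}$; see~\cite{Sh576} and Chapter~VI of~\cite{Shbook}. Further positive results assume stability in $\lambda$ and a locality property of Galois types. They are due to Shelah and Vasey~\cite{SV} for $\lambda=\aleph_0$ and to Mazari-Armida and Yang~\cite{MY} for $\lambda<2^{\aleph_0}$.

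The question is closely tied to the difference between two forms of amalgamation. If $2^\lambda<2^{\lambda^+}$, then its hypotheses imply amalgamation in $\lambda$~\cite{Sh88}. \emph{Disjoint} amalgamation in $\lambda$ would imply its conclusion, since it allows one to build a proper extension of any model of size $\lambda^+$ along a filtration. Kolesnikov and Lambie-Hanson~\cite{KLH} showed that the two properties coincide for sufficiently rich coloring classes. We show that they come apart, even under categoricity, once the color classes are known only up to finite sets. We prove the following in ZFC, for an arbitrary infinite cardinal $\lambda$.

\begin{enumerate}
\item There is an abstract elementary class in a finite language, with L\"owenheim--Skolem number $\lambda$, that is categorical in $\lambda$ and $\lambda^+$ and has no model of size $\lambda^{++}$. It has the amalgamation and joint embedding properties (Theorem~\ref{main}).
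\item If $\lambda^{\aleph_0}>\lambda$, then no such class is stable in $\lambda$. In fact, for these $\lambda$, categoricity, amalgamation and stability in $\lambda$, together with a model of size $\lambda^+$, give a model of size $\lambda^{++}$ (Theorem~\ref{positive}).
\item If $\lambda^{\aleph_0}=\lambda$, then the class in (1) can be chosen to be stable in $\lambda$ (Theorem~\ref{stable_example}).
\end{enumerate}

By Shelah's three-cardinal theorem, a ZFC example as in (1) cannot have three successive categoricity cardinals in place of two. For $\lambda=\aleph_0$, the example also shows that the definability hypothesis in~\cite{Sh88} cannot be changed from analytic to co-analytic (Remark~\ref{coanalytic}). All our examples have $\LS(K)=\lambda$; we do not address the variant of the question in which $\LS(K)<\lambda$ is required.

The construction starts from a familiar class, the well-orders of type at most $\lambda^+$ under end extension. It has one model of size $\lambda^+$ and no larger model, but it has $\lambda^+$ models of size $\lambda$. The new step is to store the well-order so that it can be read from a \emph{pair} of models $M\prec N$ but leaves no trace in a single model of size $\lambda$. We code the order by elements that have no color, and we include in the structure all finite modifications of each color class. A submodel $M$ selects enough of these sets to determine the color of everything outside $M$. On the other hand, in a model of size $\lambda$ the uncolored elements can be distributed among the $\lambda$ colors, at most one to each, and this does not change the structure. Cosets modulo finite sets are a well-known device for counterexamples in this area, going back to Hart and Shelah~\cite{HS}.

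Only the definition of an abstract elementary class is needed for (1); our reference is Chapter~4 of~\cite{Ba}. Section~\ref{sec_positive} quotes one standard fact about universal extensions.

\begin{notation}
An infinite cardinal $\lambda$ is fixed throughout. We write $\|M\|$ for the size of a structure $M$ and $K_\mu$ for the class of models in $K$ of size $\mu$. An \emph{embedding} is an isomorphism onto a $\prec$-submodel, and it is \emph{over $M$} if it fixes $M$ pointwise.

\emph{Coherence} is the axiom that $M\subseteq M'$, $M\prec N$ and $M'\prec N$ imply $M\prec M'$. \emph{Smoothness} is the axiom that the union of a continuous $\prec$-chain of $\prec$-submodels of $N$ is a $\prec$-submodel of $N$.

The symmetric difference of two sets is $A\sd B$. If $I$ is a linear order and $x\in I$, then $I_{<x}$ and $I_{\ge x}$ are the initial and final segments determined by $x$. For an ordinal $\alpha$, the ordered sum of $\alpha$ copies of $I$ is $I\cdot\alpha$.
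\end{notation}

\section{Blurred coloring structures and their extensions}

\subsection{Blurred coloring structures}

Let $L$ be the language with four sorts $P$, $T$, $C$, $X$, whose elements we call \emph{points}, \emph{tokens}, \emph{colors} and \emph{names}, with functions $\pi:T\to P\times P$ (that is, two functions into $P$) and $\chi:X\to C$, and with a relation $E\subseteq T\times X$. A reader who prefers one sort may treat the sorts as unary predicates and replace the functions by their graphs.

Given an $L$-structure $M$, points $x,y$, a color $i$ and a name $w$, put
\[
T^M_{x,y}=\pi^{-1}(x,y),\qquad X^M_i=\chi^{-1}(i),\qquad E^M_w=\{t\in T^M\mid (t,w)\in E^M\}.
\]
We call $T^M_{x,y}$ the \emph{fiber} over $(x,y)$.

\begin{definition}\label{blurred}
An $L$-structure $M$ is a \emph{blurred coloring structure} if
\begin{enumerate}
\item $|C^M|=\lambda\le|P^M|$;
\item every fiber has size $\lambda$;
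\item for every color $i$, the map $w\mapsto E^M_w$ is a bijection from $X^M_i$ onto an equivalence class of subsets of $T^M$ modulo finite sets.
\end{enumerate}
A \emph{coloring} of $M$ is a function $c:T^M\to C^M$ that takes every value $\lambda$ times on every fiber and is such that, for every color $i$, we have $c^{-1}(i)=E^M_w$ for some $w\in X^M_i$. We say that $M$ is \emph{standard} if $\|M\|=\lambda$ and $M$ has a coloring.
\end{definition}

In this section and the next, ``structure'' means blurred coloring structure.

\begin{remark}\label{names}
Every structure satisfies $\|M\|=|P^M|$. Clause (3) has two further consequences.
\begin{enumerate}
\item If $M\subseteq N$ are structures with the same points, tokens and colors, then $M=N$.
\item Suppose that $h$ maps the points, tokens and colors of $M$ bijectively to those of $N$ and commutes with $\pi$. Suppose also that for every $i\in C^M$ there are $w\in X^M_i$ and $v\in X^N_{h(i)}$ with $h[E^M_w]=E^N_v$. Then $h$ extends uniquely to an isomorphism of $M$ with $N$. The extension sends each $u\in X^M_i$ to the name in $X^N_{h(i)}$ of the set $h[E^M_u]$.
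\end{enumerate}
\end{remark}

\begin{proposition}\label{standard_unique}
Up to isomorphism, there is exactly one standard structure.
\end{proposition}

\begin{proof}
For existence, take $\lambda$ points and $\lambda$ colors, put $\lambda$ tokens of each color over each pair of points, and add one name for each finite modification of each color class. For uniqueness, let $M$ and $N$ be standard and fix a coloring of each. Choose bijections between their points and between their colors. In corresponding fibers, match the tokens of corresponding colors. Now apply Remark~\ref{names}(2).
\end{proof}

A standard structure has many colorings, and any given token can receive any color. The next definition explains how a substructure removes this ambiguity for the tokens outside it.

\begin{definition}
For structures $M$ and $N$, write $M\sqsubseteq N$ if $M$ is a substructure of $N$ and
\begin{enumerate}
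\item $C^M=C^N$;
\item $T^M_{x,y}=T^N_{x,y}$ for all $x,y\in P^M$;
\item $E^N_w\sd E^N_{w'}\subseteq T^M$ for every color $i$ and all $w,w'\in X^M_i$.
\end{enumerate}
In this case, a token $t\in T^N\setminus T^M$ \emph{has color $i$ over $M$} if $t\in E^N_w$ for some, equivalently every, $w\in X^M_i$. The token is \emph{blank over $M$} if it has no color over $M$.
\end{definition}

\begin{remark}\label{agree}
The relation $\sqsubseteq$ is transitive. If $M\subseteq M'$ and both $M\sqsubseteq N$ and $M'\sqsubseteq N$, then a token in $T^N\setminus T^{M'}$ has the same colors over $M$ as over $M'$. Indeed, both can be computed using names from $M$.
\end{remark}

\subsection{The strong substructure relation}

Blank tokens will code a linear order on the new points of an extension. To treat our two examples together, we allow this order to be built from copies of a fixed order $H$.

\begin{definition}
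A \emph{block} is a non-empty linear order $H$ of size at most $\lambda$ such that
\begin{enumerate}
\item every non-empty subset of $H$ has an infimum;
\item for every $x\in H$, we have $H_{\ge x}\cong H$, and $H_{<x}\cong H\cdot\beta$ for some ordinal $\beta$.
\end{enumerate}
An \emph{$H$-order} is a linear order isomorphic to $H\cdot\alpha$ for some ordinal $\alpha\ge0$.
\end{definition}

The one-point order is a block, and for this block the $H$-orders are the well-orders. This case is enough to answer Grossberg's question. A second block will appear in Section~\ref{sec_stable}. For now, fix any block $H$.

\begin{lemma}\label{orders}
A well-ordered sum of $H$-orders is an $H$-order. Moreover, if $I$ is a non-empty $H$-order, then
\begin{enumerate}
\item $I$ has a least element;
\item $I_{<x}$ and $I_{\ge x}$ are $H$-orders for every $x\in I$;
\item for every non-empty $A\subseteq I$, the set $\bigcup_{x\in A}I_{<x}$ is either $I$ or $I_{<z}$ for some $z\in I$.
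\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is clear, and (2) follows by cutting the copy of $H$ that contains $x$. Every non-empty subset of $I$ has an infimum, which can be computed in the first copy of $H$ that meets it. This gives (1). In (3), if $A$ has no upper bound, the union is $I$. Otherwise the infimum $z$ of the set of upper bounds is the least upper bound of $A$, and the union is $I_{<z}$.
\end{proof}

\begin{definition}\label{strong}
Write $M\prec N$ if $M\sqsubseteq N$ and there is a linear order $<$ that makes $I=P^N\setminus P^M$ an $H$-order and satisfies the following, for all points $x,y$ of $N$ that are not both in $M$.
\begin{enumerate}
\item No token in $T^N_{x,y}$ has two colors over $M$, and for each color $i$ there are $\lambda$ tokens in $T^N_{x,y}$ that have color $i$ over $M$.
\item If $x\in P^M$, or if $x,y\in I$ and $x<y$, then exactly one token in $T^N_{x,y}$ is blank over $M$. Otherwise no token in $T^N_{x,y}$ is blank over $M$.
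\end{enumerate}
By (2), the order is determined by the pair $M\subseteq N$. We denote it by $I(M,N)$.
\end{definition}

Thus the blank tokens say that $N$ is an end extension of $M$, but they say nothing about an order within $M$. In particular, the extension does not depend on any identification of $M$ with an ordered set, as the next lemma makes precise.

\begin{lemma}\label{extensions}
\begin{enumerate}
\item For every structure $M$ and every $H$-order $I$, there is $N$ such that $M\prec N$ and $I(M,N)\cong I$.
\item Suppose that $M\prec N$ and $M'\prec N'$. Any two isomorphisms $f:M\to M'$ and $g:I(M,N)\to I(M',N')$ have a common extension to an isomorphism $N\to N'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Add a copy of $I$ to the points of $M$. Over each new pair of points, add $\lambda$ tokens labeled $i$ for each color $i$, together with one unlabeled token if Definition~\ref{strong}(2) calls for it. For $w\in X^M_i$, let $E^N_w$ consist of $E^M_w$ and all the new tokens labeled $i$. For a fixed $i$, these sets are distinct and lie in one class modulo finite sets. Add to $X_i$ one new name for each remaining member of that class.

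(2) Let $h$ be given by $f\cup g$ on points and by $f$ on colors and on the tokens of $M$. On each new fiber, define $h$ to be a bijection onto the corresponding fiber of $N'$ that takes tokens of color $i$ over $M$ to tokens of color $f(i)$ over $M'$, and takes the blank token, if there is one, to the blank token. Definition~\ref{strong} guarantees that this is possible. Then $h[E^N_w]=E^{N'}_{f(w)}$ for every $w\in X^M$. By Remark~\ref{names}(2), $h$ extends to an isomorphism, and this isomorphism agrees with $f$ on $X^M$.
\end{proof}

\begin{lemma}\label{chains}
The relation $\prec$ is a partial order. If $M_0\prec M_1\prec M_2$, then
\[
I(M_0,M_2)=I(M_0,M_1)+I(M_1,M_2).
\]
If $\langle M_j\mid j<\delta\rangle$ is a continuous $\prec$-chain, then its union $N$ is a structure and $M_j\prec N$ for all $j<\delta$.
\end{lemma}

\begin{proof}
Reflexivity and antisymmetry are clear. Suppose that $M_0\prec M_1\prec M_2$. By Remark~\ref{agree}, we have $M_0\sqsubseteq M_2$, and the tokens outside $M_1$ have the same colors over $M_0$ as over $M_1$. So the displayed sum satisfies Definition~\ref{strong} for the pair $M_0\subseteq M_2$: use $M_0\prec M_1$ for the fibers in $M_1$ and $M_1\prec M_2$ for the others.

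For the last statement we may assume that $\delta$ is a limit ordinal. Neither the set of colors nor any fiber grows along the chain. If $w,w'\in X^{M_j}_i$ are distinct, then $E^N_w\sd E^N_{w'}=E^{M_j}_w\sd E^{M_j}_{w'}$, which is finite and non-empty. If $w\in X^N_i$ and $F\subseteq T^N$ is finite, choose $M_j$ containing $w$ and $F$; the name in $X_i^{M_j}$ of $E^{M_j}_w\sd F$ is then a name in $N$ of $E^N_w\sd F$. Hence $N$ is a structure and $M_j\sqsubseteq N$ for all $j$. By continuity, $P^N\setminus P^{M_j}$ is the underlying set of the $H$-order
\[
\sum_{j\le k<\delta}I(M_k,M_{k+1}).
\]
The argument of the first paragraph, applied to each fiber at the stage where it appears, shows that this order witnesses $M_j\prec N$.
\end{proof}

\subsection{The intermediate structures form a chain}

\begin{notation}\label{segments}
Suppose that $M\prec N$ and let $I=I(M,N)$. We assign to each element of $N$ a finite subset of $I$, its \emph{support}. A color has empty support, a point $x$ has support $\{x\}\cap I$, and a token in $T^N_{x,y}$ has support $\{x,y\}\cap I$. The support of a name $v\in X^N_i$ is the union of the supports of the tokens in $E^N_v\sd E^N_w$, where $w\in X^M_i$. This does not depend on $w$, since the tokens of $M$ have empty support.

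For $x\in I$, let $N_x$ be the substructure of $N$ consisting of the elements whose support is contained in $I_{<x}$.
\end{notation}

\begin{proposition}\label{intermediate}
Suppose that $M\prec N$ and let $I=I(M,N)$.
\begin{enumerate}
\item For every $x\in I$, we have $M\prec N_x\prec N$ and $I(M,N_x)=I_{<x}$.
\item If $M\subseteq M'\prec N$, then $M'=N$ or $M'=N_x$ for some $x\in I$.
\item For every non-empty $A\subseteq I$, the union $\bigcup_{x\in A}N_x$ is either $N$ or $N_z$ for some $z\in I$.
\end{enumerate}
Consequently, $\prec$ satisfies coherence and smoothness.
\end{proposition}

\begin{proof}
(1) Fix a color $i$ and $w\in X^M_i$. As $v$ ranges over $X^{N_x}_i$, the set $E^N_v$ ranges over all $E^N_w\sd F$ with $F\subseteq T^{N_x}$ finite. The intersections of these sets with $T^{N_x}$ are distinct and form a class modulo finite sets. It follows that $N_x$ is a structure and $M\sqsubseteq N_x\sqsubseteq N$. By Remark~\ref{agree} and Lemma~\ref{orders}(2), the order $I_{<x}$ witnesses $M\prec N_x$ and the order $I_{\ge x}$ witnesses $N_x\prec N$.

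(2) Let $J=P^N\setminus P^{M'}$. A token outside $M'$ is blank over $M'$ if and only if it is blank over $M$. Comparing Definition~\ref{strong}(2) for the two pairs, we see that $J$ is a final segment of $I$ and that $I(M',N)$ is $J$ with the order inherited from $I$. By Lemma~\ref{orders}(1), either $J$ is empty or $J=I_{\ge x}$ for some $x$. Let $N'$ be $N$ in the first case and $N_x$ in the second.

The structures $M'$ and $N'$ have the same points, tokens and colors. If $v\in X^{M'}_i$ and $w\in X^M_i$, then $E^N_v\sd E^N_w\subseteq T^{M'}$, because $M'\sqsubseteq N$ and both names are in $M'$. Hence $v\in N'$. Thus $M'\subseteq N'$, and Remark~\ref{names}(1) gives $M'=N'$.

(3) This follows from Lemma~\ref{orders}(3), since supports are finite.

Coherence follows from (1) and (2). For smoothness, take $M$ to be the first member of the chain and apply all three parts.
\end{proof}

\section{Categoricity in two successive powers does not give a larger model}

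Let $K(H)$ be the class of all structures $N$ for which there is a standard $M\prec N$ such that $I(M,N)\cong H\cdot\alpha$ for some $\alpha\le\lambda^+$. We call $(K(H),\prec)$ a \emph{blurred coloring class}. This section is devoted to the following theorem.

\begin{theorem}\label{main}
Let $H$ be a block, for instance the one-point order. Then $(K(H),\prec)$ is an abstract elementary class with L\"owenheim--Skolem number $\lambda$, and
\begin{enumerate}
\item $K(H)$ has exactly one model of size $\lambda$ and exactly one model of size $\lambda^+$, up to isomorphism;
\item $K(H)$ has no model of any other size;
\item $K(H)$ has the amalgamation and joint embedding properties.
\end{enumerate}
\end{theorem}

Since $1\le|H|\le\lambda$, a structure $N$ as in the definition of $K(H)$ has size $\lambda$ if $\alpha<\lambda^+$, and size $\lambda^+$ if $\alpha=\lambda^+$. The proof rests on a contrast between these two cases. A model of size $\lambda$ retains nothing of the order, whereas a model of size $\lambda^+$ retains enough of it to be maximal.

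\begin{lemma}\label{forget}
If $M$ is standard, $M\prec N$, and $\|N\|=\lambda$, then $N$ is standard.
\end{lemma}

\begin{proof}
Let $c$ be a coloring of $M$. For each color $i$, let $w_i\in X^M_i$ be the name of $c^{-1}(i)$. By Definition~\ref{strong}(1), the sets $E^N_{w_i}$ are pairwise disjoint, and each of them contains $\lambda$ tokens from every fiber of $N$. Let $B$ be the set of tokens that belong to none of them. Since $|B|\le\lambda$, there is an injection $g:B\to C^N$. Define
\[
c'(t)=
\begin{cases}
i, & \text{if } t\in E^N_{w_i};\\
g(t), & \text{if } t\in B.
\end{cases}
\]
The set $(c')^{-1}(i)$ differs from $E^N_{w_i}$ by at most one token, so it has a name in $X^N_i$. Thus $c'$ is a coloring of $N$.
\end{proof}

\begin{corollary}\label{small}
The models of size $\lambda$ in $K(H)$ are exactly the standard structures. If $N\in K(H)$ and $A\subseteq N$ has size at most $\lambda$, then $A$ is contained in a standard $M'\prec N$.
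\end{corollary}

\begin{proof}
The first statement follows from Lemma~\ref{forget}. For the second, we may assume that $\|N\|=\lambda^+$. Take a standard $M\prec N$ with $I=I(M,N)\cong H\cdot\lambda^+$. As $\lambda^+$ is regular, the supports of the elements of $A$ are all contained in some $I_{<x}$. Then $A\subseteq N_x$ and $\|N_x\|=\lambda$. By Proposition~\ref{intermediate}(1) and Lemma~\ref{forget}, we can take $M'=N_x$.
\end{proof}

\begin{lemma}\label{maximal}
If $N\prec N'$ are in $K(H)$ and $\|N\|=\lambda^+$, then $N=N'$.
\end{lemma}

\begin{proof}
Suppose that $N\ne N'$. By Remark~\ref{names}(1), there is a point $y\in P^{N'}\setminus P^N$. By Corollary~\ref{small}, there is a standard $M\prec N'$ that contains $y$. For each color $i$, choose $w_i\in X^M_i$ and $v_i\in X^N_i$, and let
\[
D=\bigcup_{i\in C^{N'}}\bigl(E^{N'}_{w_i}\sd E^{N'}_{v_i}\bigr).
\]
This is a union of $\lambda$ finite sets. The fibers $T^{N'}_{x,y}$, for $x\in P^N\setminus P^M$, are $\lambda^+$ pairwise disjoint sets, so we can fix such an $x$ with $T^{N'}_{x,y}\cap D=\emptyset$.

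The tokens in this fiber lie outside both $M$ and $N$. As they avoid $D$, they have the same colors over $M$ as over $N$. Since $x\in P^N$ and $y\notin P^N$, one of them is blank over $N$. Since $x\notin P^M$ and $y\in P^M$, none of them is blank over $M$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The class $K(H)$ and the relation $\prec$ are invariant under isomorphisms. By Lemma~\ref{chains} and Proposition~\ref{intermediate}, $\prec$ is a partial order refining the substructure relation, and it satisfies coherence and smoothness. We have already observed that all models have size $\lambda$ or $\lambda^+$, which is (2). Together with Corollary~\ref{small}, this shows that the L\"owenheim--Skolem number is $\lambda$.

Let $\langle M_j\mid j<\delta\rangle$ be a continuous $\prec$-chain in $K(H)$ with union $N$. By Lemma~\ref{chains}, $M_j\prec N$ for all $j$, and we must check that $N\in K(H)$. If some $M_j$ has size $\lambda^+$, then $N=M_j$ by Lemma~\ref{maximal}. Otherwise all the $M_j$ are standard. Write $I(M_0,N)\cong H\cdot\alpha$. Every element of this order belongs to one of the initial segments $I(M_0,M_j)$, so it has at most $\lambda$ predecessors. Hence $\alpha\le\lambda^+$ and $N\in K(H)$. This completes the verification of the axioms.

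Categoricity in $\lambda$ follows from Corollary~\ref{small} and Proposition~\ref{standard_unique}. A model of size $\lambda^+$ exists by Lemma~\ref{extensions}(1). If $N$ and $N'$ are two such models, there are standard $M\prec N$ and $M'\prec N'$ with
\[
I(M,N)\cong H\cdot\lambda^+\cong I(M',N').
\]
Since $M\cong M'$, Lemma~\ref{extensions}(2) gives $N\cong N'$. This proves (1).

For (3), suppose that $M\prec N$ and $M\prec N'$ in $K(H)$. Write $I(M,N)\cong H\cdot\alpha$ and $I(M,N')\cong H\cdot\alpha'$, where we may assume that $\alpha'\le\alpha$. Then $I(M,N')$ is isomorphic to $I(M,N)$ or to some $I(M,N)_{<x}$. By Proposition~\ref{intermediate}(1) and Lemma~\ref{extensions}(2), $N'$ embeds into $N$ over $M$, so $N$ is itself an amalgam. Finally, any two models have isomorphic $\prec$-submodels of size $\lambda$, so joint embedding follows from amalgamation.
\end{proof}

\begin{remark}
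Disjoint amalgamation in $\lambda$ fails in $K(H)$ for every pair of proper extensions. Indeed, by Proposition~\ref{intermediate}(2), every $M'$ with $M\subsetneq M'\prec N$ contains the least point of $I(M,N)$.
\end{remark}

\begin{remark}\label{coanalytic}
Let $\lambda=\aleph_0$ and let $H$ be the one-point order. Then $K(H)$ has one countable model and one uncountable model. Its countable models form a single isomorphism class, which is a Borel set. For countable structures, $M\prec N$ is the conjunction of a Borel condition with the statement that the order coded by the blank tokens is a well-order, so $\prec$ is co-analytic. Shelah's positive answer in~\cite{Sh88} applies whenever the set of countable models and the relation $\prec$ between them are analytic.
\end{remark}

\section{Stability gives a larger model when $\lambda^{\aleph_0}>\lambda$}
\label{sec_positive}

When $H$ is the one-point order, the position of a point in $I(M,N)$ is preserved by embeddings over $M$. So there are $\lambda^+$ Galois types over a model of size $\lambda$, and the class is not stable in $\lambda$. Here we show that for some cardinals this is unavoidable. Unlike the results of~\cite{MY,SV}, the next theorem assumes categoricity in $\lambda$ and makes no locality assumption on types.

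\begin{theorem}\label{positive}
Suppose that $\lambda^{\aleph_0}>\lambda$. Let $K$ be an abstract elementary class with $\LS(K)\le\lambda$ that is categorical in $\lambda$, has amalgamation in $\lambda$, is stable in $\lambda$, and has a model of size $\lambda^+$. Then no model of size $\lambda^+$ is maximal. In particular, $K$ has a model of size $\lambda^{++}$.
\end{theorem}

Recall that $K$ is \emph{stable in $\lambda$} if there are at most $\lambda$ Galois types over each $M\in K_\lambda$. For $M\prec N$ in $K_\lambda$, we say that $N$ is \emph{universal over $M$} if every extension of $M$ in $K_\lambda$ embeds into $N$ over $M$. The following is due to Shelah; see Claim~II.1.16 of~\cite{Shbook} or Section~2 of~\cite{GV}.

\begin{fact}\label{universal}
Suppose that $\LS(K)\le\lambda$, that $K_\lambda$ has amalgamation, joint embedding and no maximal models, and that $K$ is stable in $\lambda$. Then for every $M\in K_\lambda$ there is $N\in K_\lambda$ that is universal over $M$.
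\end{fact}

We first show that a maximal model produces an analogue of the least point of $I(M,N)$. The proof begins with a version of Shelah's maximal triple argument from~\cite{Sh88,Sh576}.

\begin{lemma}\label{next_point}
Suppose that $\LS(K)\le\lambda$, that $K$ is categorical and has amalgamation in $\lambda$, and that $K$ has a maximal model of size $\lambda^+$. Let $M\prec N$ be in $K_\lambda$, with $N$ universal over $M$. Then there is $b\in N\setminus M$ that belongs to every $N'\prec N$ that is universal over $M$.
\end{lemma}

\begin{proof}
Write the maximal model as the union of a strictly increasing continuous chain $\langle M_j\mid j<\lambda^+\rangle$ in $K_\lambda$, and fix $a\in M_1\setminus M_0$. We attempt to build an increasing continuous chain $\langle A_j\mid j<\lambda^+\rangle$ in $K_\lambda$ and an increasing continuous sequence of embeddings $f_j:M_j\to A_j$ whose ranges omit $a$. Start with $A_0=M_1$ and the inclusion $f_0$, and take unions at limit stages. The attempt must fail, since otherwise the union of the $f_j$ would embed the maximal model as a proper submodel of $\bigcup_jA_j$.

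So at some stage $j$, every embedding of $M_{j+1}$ that extends $f_j$ and maps into an extension of $A_j$ in $K_\lambda$ has $a$ in its range. Since $M_j\cong M$, we can transfer this configuration to $M$. We obtain extensions $A,M^+\in K_\lambda$ of $M$ and an element $a'\in A\setminus M$ with the following property:
\begin{itemize}
\item[$(*)$] if $M\prec B\in K_\lambda$, and $f:A\to B$ and $g:M^+\to B$ are embeddings over $M$, then $f(a')\in g[M^+]$.
\end{itemize}
By amalgamation, there are $B\in K_\lambda$ with $N\prec B$ and an embedding $f:A\to B$ over $M$. Let $b=f(a')$, so $b\notin M$. If $N'\prec N$ is universal over $M$, then $M^+$ embeds into $N'$ over $M$, and $(*)$ gives $b\in N'$. The case $N'=N$ shows that $b\in N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{positive}]
Suppose that some model of size $\lambda^+$ is maximal. We will find $\lambda^{\aleph_0}$ distinct elements in a model of size $\lambda$. Categoricity in $\lambda$ and the existence of a larger model imply that $K_\lambda$ has joint embedding and no maximal models, so Fact~\ref{universal} applies.

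By recursion on the length of $s\in{}^{<\omega}\lambda$, we choose $M_s\prec N_s$ in $K_\lambda$ with $N_s$ universal over $M_s$. For $s=\emptyset$, take any such pair. Given $M_s$ and $N_s$, build a continuous chain $\langle A_j\mid j\le\lambda\rangle$ in $K_\lambda$ such that $A_0=M_s$ and each $A_{j+1}$ is universal over $A_j$. Since $A_\lambda$ embeds into $N_s$ over $M_s$, we may assume that $A_\lambda\prec N_s$. For $j<\lambda$, put $M_{s\cat j}=A_j$ and $N_{s\cat j}=A_{j+1}$. Then, for all $j<k<\lambda$,
\begin{equation}\label{nested}
M_s\prec M_{s\cat j}\prec N_{s\cat j}\prec M_{s\cat k}\prec N_{s\cat k}\prec N_s.
\end{equation}

For $\eta\in{}^\omega\lambda$, let $M_\eta=\bigcup_{n<\omega}M_{\eta\restriction n}$. By \eqref{nested} and smoothness, $M_\eta\prec N_{\eta\restriction n}$ for every $n$. We claim that $N_{\eta\restriction n}$ is universal over $M_\eta$. Let $s=\eta\restriction n$ and $k=\eta(n)+1$. Then $M_\eta\prec N_{\eta\restriction(n+1)}\prec M_{s\cat k}$. By amalgamation, any extension of $M_\eta$ in $K_\lambda$ embeds over $M_\eta$ into an extension of $M_{s\cat k}$ in $K_\lambda$. It therefore embeds over $M_\eta$ into $N_{s\cat k}\prec N_s$, as claimed.

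Apply Lemma~\ref{next_point} to the pair $M_\eta\prec N_\emptyset$. We get an element $b_\eta\notin M_\eta$ that belongs to $N_{\eta\restriction n}$ for every $n$. Suppose that $\eta$ and $\nu$ first differ at $n$, with $\eta(n)<\nu(n)$. By~\eqref{nested},
\[
b_\eta\in N_{\eta\restriction(n+1)}\subseteq M_{\nu\restriction(n+1)}\subseteq M_\nu,
\]
so $b_\eta\ne b_\nu$. Hence $\lambda^{\aleph_0}\le\|N_\emptyset\|=\lambda$, contrary to our assumption.

Thus every model of size $\lambda^+$ has a proper extension, which can be taken to have size $\lambda^+$. The union of a strictly increasing continuous chain of length $\lambda^{++}$ in $K_{\lambda^+}$ has size $\lambda^{++}$.
\end{proof}

\section{A stable class for each $\lambda=\lambda^{\aleph_0}$}
\label{sec_stable}

It remains to show that the assumption on cardinal arithmetic in Theorem~\ref{positive} is exactly what is needed. The proof of that theorem suggests the example: the elements $b_\eta$ are arranged like the lexicographic order on ${}^\omega\lambda$, and we use this order as a block.

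\begin{theorem}\label{stable_example}
The following are equivalent for an infinite cardinal $\lambda$.
\begin{enumerate}
\item $\lambda^{\aleph_0}=\lambda$.
\item There is an abstract elementary class with L\"owenheim--Skolem number at most $\lambda$ that has the amalgamation property, is stable in $\lambda$, is categorical in $\lambda$ and $\lambda^+$, and has no model of size $\lambda^{++}$.
\end{enumerate}
\end{theorem}

Let $H$ be the set ${}^\omega\lambda$ with the lexicographic order. Grouping sequences by their first entry shows that $H\cong H\cdot\lambda$.

\begin{lemma}\label{lex_block}
If $\lambda^{\aleph_0}=\lambda$, then $H$ is a block.
\end{lemma}

\begin{proof}
The assumption says that $|H|=\lambda$. Given a non-empty $A\subseteq H$, define $z\in H$ recursively by
\[
z(n)=\min\{a(n)\mid a\in A,\ a\restriction n=z\restriction n\}.
\]
Then $z$ is a lower bound of $A$. If $y>z$ and the two sequences first differ at $n$, then any $a\in A$ that extends $z\restriction(n+1)$ is below $y$. So $z$ is the infimum of $A$.

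Fix $x\in H$. The sequences below $x$ that first differ from it at $n$ form an interval isomorphic to $H\cdot x(n)$, and these intervals increase with $n$. Therefore $H_{<x}\cong H\cdot\beta$ for the ordinal $\beta=\sum_{n<\omega}x(n)$. The sequences above $x$ that first differ from it at $n$ form an interval isomorphic to $H\cdot\lambda$, and these intervals decrease with $n$. So the order type of $H_{\ge x}$ is independent of $x$. Taking $x$ to be the zero sequence, we see that it is the order type of $H$.
\end{proof}

The next lemma is the analogue of the fact that all non-trivial bounded half-open intervals of the long line are isomorphic.

\begin{lemma}\label{absorb}
For every $\beta<\lambda^+$, we have $H\cdot(\beta+1)\cong H$.
\end{lemma}

\begin{proof}
If $\beta<\lambda$, then
\[
H\cdot\beta+H\cong H\cdot(\beta+\lambda)=H\cdot\lambda\cong H.
\]
The case $\beta=\lambda$ reduces to the case $\beta=1$, since $H\cdot\lambda\cong H$.

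For $\beta>\lambda$ we use induction. It is enough to show that $H\cdot\beta\cong H\cdot\gamma$ for some $\gamma\le\lambda$. If $\beta$ is a successor ordinal, the inductive hypothesis gives this with $\gamma=1$. If $\beta$ is a limit ordinal, let $\gamma=\cf(\beta)$ and choose a strictly increasing sequence $\langle\beta_j\mid j<\gamma\rangle$ of successor ordinals cofinal in $\beta$. The intervals $[\sup_{k<j}\beta_k,\beta_j)$ partition $\beta$, and the order type of each is a successor ordinal less than $\beta$. Applying the inductive hypothesis to each interval gives $H\cdot\beta\cong H\cdot\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable_example}]
The implication $(2)\Rightarrow(1)$ follows from Theorem~\ref{positive}. Assume (1). By Lemma~\ref{lex_block} and Theorem~\ref{main}, we only have to show that $K(H)$ is stable in $\lambda$.

Let $M\in K(H)$ have size $\lambda$. By Lemma~\ref{extensions}(1), there is $N$ with $M\prec N$ and $I(M,N)\cong H$. Then $N\in K(H)$ and $\|N\|=\lambda$. If $N'\in K(H)$ is any extension of $M$ of size $\lambda$, then $I(M,N')\cong H\cdot\beta$ for some $\beta<\lambda^+$. By Lemma~\ref{absorb}, there is $x\in I(M,N)$ with $I(M,N)_{<x}\cong H\cdot\beta$. Proposition~\ref{intermediate}(1) and Lemma~\ref{extensions}(2) now give an isomorphism over $M$ from $N'$ onto $N_x\prec N$. So $N$ is universal over $M$. It realizes every Galois type over $M$, and hence there are at most $\lambda$ such types.
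\end{proof}

\end{document}
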